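# Miljutin's theorem fails for Eberlein compacta and for Hilbert balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact space $X$ we construct, in ZFC, a compact space $K$ of the same dimension such that every compact $L$ with $C(L)$ isomorphic to $C(K)$ contains a copy of $X$. If $X$ is metrizable, then $K$ is a weakly compact subset of $\ell_2(\omega_1)$. Thus Miljutin's theorem fails for Eberlein compacta of the least uncountable weight, and Pełczyński's dimension problem has a positive answer in ZFC. We also prove that if $B_H$ is the ball of a sufficiently large Hilbert space in its weak topology, then $C(B_H)$ is not isomorphic to $C(L)$ for any zero-dimensional $L$. Finally, we solve Marciszewski's problem on zero-dimensional subspaces of Eberlein compacta.

## 1. Introduction

Compact spaces are Hausdorff, scalars are real, operators are bounded and linear, and $\dim$ is the covering dimension. We write $C(K)\hookrightarrow C(L)$ if $C(K)$ is isomorphic to a subspace of $C(L)$. A compact space is *Eberlein* if it is homeomorphic to a weakly compact subset of a Banach space, and *uniform Eberlein* if that space can be taken to be a Hilbert space.

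### Previous results

Miljutin [Mi] proved that $C(K)\cong C(2^\omega)$ for every uncountable metrizable compact $K$. So, for metrizable $K$, the isomorphism type of $C(K)$ is always realized by a zero-dimensional space. Pełczyński [Pe] extended this to compact groups. The main known counterexamples for general compacta are the following.

* Koszmider [Ko1] gave the first one, using spaces with few operators; see also [Pl1]. Avilés and Koszmider [AKo] gave another, a continuous image of a Radon–Nikodým compactum which is not Radon–Nikodým. These ZFC examples have weight $\mathfrak c$.
* Plebanek [Pl3] gave a ccc Corson compact example, assuming $\operatorname{cof}(\mathcal N)=\omega_1$.
* Pełczyński asked whether for each $n$ there is an $n$-dimensional compact $K$ such that $C(L)\cong C(K)$ implies $\dim L\ge n$ [Ko2, Problem 4]. Głodkowski [Gl] obtained such spaces assuming $\diamondsuit$, with the stronger conclusion $\dim L=n$.

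None of these examples is Eberlein. For Eberlein $K$ there are results in the positive direction. The space $C(K)$ is complemented in $C(L)$ for some zero-dimensional Eberlein $L$ [AA]. If $K$ is nonmetrizable, then a closed subset of $K$ maps onto a nonmetrizable zero-dimensional space [Ko3].

Marciszewski [Ma] studied whether $K$ must itself contain a nonmetrizable zero-dimensional closed subspace. He found a counterexample from a Luzin set, proved a consistent positive result for weights above $\omega_1$, and asked whether a positive answer is consistent for weight $\omega_1$. Problems on $C(K)$ for Eberlein compacta and Hilbert balls are surveyed in [AKa].

### New results

**Theorem A.** *Let $X$ be a nonempty compact space and let $\tau=\max\{w(X),\aleph_0\}$. There is a compact space $K$ of weight $\tau^+$, with $\dim K=\dim X$, such that every compact $L$ satisfying*
$$C(K)\hookrightarrow C(L)\hookrightarrow C(K)$$
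*contains a homeomorphic copy of $X$. If $X$ is metrizable, then $K$ is uniform Eberlein of weight $\omega_1$.*

Taking $X=[0,1]^n$, or the Hilbert cube, answers Pełczyński's question in ZFC.

**Corollary.** *For each $n\in\{1,2,\dots,\infty\}$ there is an $n$-dimensional uniform Eberlein compactum $K$ of weight $\omega_1$ such that $C(L)\cong C(K)$ implies $\dim L\ge n$. In particular, $C(K)$ is not isomorphic to $C(L)$ for any zero-dimensional $L$.*

The next theorem shows that a classical space is already a counterexample. Let $B_H$ be the closed unit ball of a Hilbert space $H$, with the weak topology. Let $\mathfrak c^{+\omega}$ be the supremum of $\mathfrak c,\mathfrak c^+,\mathfrak c^{++},\dots$; it equals $\aleph_\omega$ if $\mathfrak c<\aleph_\omega$.

**Theorem B.** *If $H$ has density at least $\mathfrak c^{+\omega}$, then no zero-dimensional compact $L$ satisfies $C(B_H)\hookrightarrow C(L)\hookrightarrow C(B_H)$. In particular, $C(B_H)$ is not isomorphic to $C(L)$ for any zero-dimensional $L$.*

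I do not know whether Theorem B holds for all nonseparable $H$. However, the obvious candidate for $L$ fails in every uncountable density. Let $A(\kappa)$ be the one-point compactification of a discrete set of size $\kappa$. Avilés [Av1] showed that $B_{\ell_2(\kappa)}$ is a continuous image of $A(\kappa)^\omega$.

**Theorem C.** *Let $K_1,K_2$ be nonempty compact spaces in which no nonempty open set is ccc. Then $C(K_1\times K_2)$ does not embed isomorphically into $C(B_H)$ for any $H$. In particular, if $H$ has uncountable density $\kappa$, then $C(B_H)$ is isomorphic neither to $C(A(\kappa)^\omega)$ nor to $C(B_H\times B_H)$.*

The last result answers the closing problem of [Ma].

**Theorem D.** *If $\mathfrak b>\omega_1$, then every nonmetrizable Eberlein compactum contains a nonmetrizable zero-dimensional closed subspace.*

Section 2 extracts continuous maps from isomorphic embeddings. Section 3 combines this with a topological rigidity construction to prove Theorem A. Sections 4 and 5 treat Hilbert balls and do not use Section 3. Section 6 is independent of the rest. The facts from infinite combinatorics that we use can be found in [Je].

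## 2. A localization lemma

A continuous surjection of compact spaces is *irreducible* if no proper closed subset of its domain maps onto its range. Every continuous surjection of compact spaces has an irreducible restriction to a closed set. If $\pi:Q\to P$ is irreducible and $O\subseteq Q$ is nonempty and open, then $\pi(O)$ contains the nonempty open set $P\setminus\pi(Q\setminus O)$.

For surjective isomorphisms and $P=L$, the existence of $\psi$ in the next lemma is due to Plebanek [Pl2]. We follow his use of Hahn–Banach extensions and lower semicontinuity. Choosing the extensions from an irreducible family removes the need for surjectivity.

**Lemma 2.1.** *Let $S:C(L)\to C(K)$ be an isomorphic embedding and let $P\subseteq L$ be nonempty and closed. There are a closed set $F\subseteq K$, a continuous map $\psi:F\to P$ and an operator $E:C(L)\to C(K)$ such that $\psi(F)$ has nonempty interior in $P$ and*
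$$|Eg(x)-g(\psi(x))|\le \tfrac14\|g\|\qquad(x\in F,\ g\in C(L)).$$

*Proof.* Assume $\|Sg\|\ge\|g\|$ for all $g$, and put $\nu_x=S^*\delta_x$. Consider the weak\* compact set of Radon measures $m$ on $K$ such that $\|m\|\le1$ and $S^*m=\delta_y$ for some $y\in P$. The map $\pi(m)=y$ is continuous, and it is onto $P$ by the Hahn–Banach theorem. Restrict it to an irreducible map $\pi:Q\to P$.

For open $U\subseteq L$, the function $x\mapsto|\nu_x|(U)$ is bounded and lower semicontinuous. Define
$$\Lambda_m(U)=\int_K|\nu_x|(U)\,d|m|(x).$$
This is the supremum of $\int f\,dm$ over the continuous $f$ with $|f(x)|\le|\nu_x|(U)$ for all $x$. Hence it is lower semicontinuous in $m$. By monotone convergence for directed families of lower semicontinuous functions,
$$\Lambda_m(L\setminus\{y\})=\sup\{\Lambda_m(U): U\text{ open},\ y\notin\overline U\}.$$

Let $\ell=\sup_{m\in Q}\Lambda_m(L\setminus\{\pi(m)\})\le\|S\|$. Choose $m_0\in Q$ and an open set $U$ with $\pi(m_0)\notin\overline U$ and $\Lambda_{m_0}(U)>\ell-\frac1{16}$. Choose a continuous $h:L\to[0,1]$ which vanishes on $\overline U$ and equals $1$ on an open neighbourhood $V$ of $\pi(m_0)$. The set
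$$O=\{m\in Q:\pi(m)\in V,\ \Lambda_m(U)>\ell-\tfrac1{16}\}$$
is nonempty and open in $Q$. Define
$$Eg=\frac{Sh\cdot S(hg)}{\max\{(Sh)^2,1/4\}}.$$

Let $m\in O$, $y=\pi(m)$ and $N=L\setminus(\overline U\cup\{y\})$. The sets $U$ and $N$ are disjoint open subsets of $L\setminus\{y\}$, so $\Lambda_m(N)<\frac1{16}$. Since $\int Sh\,dm=h(y)=1$, we get
$$\int_K\bigl(|Sh(x)|-8|\nu_x|(N)\bigr)\,d|m|(x)>\tfrac12 .$$
As $\|m\|\le1$, some $x\in K$ satisfies $|Sh(x)|>\frac12+8|\nu_x|(N)$. For this $x$ and every $g\in C(L)$,
$$|Eg(x)-g(y)|=\frac{\left|\int h\,(g-g(y))\,d\nu_x\right|}{|Sh(x)|}\le\frac{2\|g\|\,|\nu_x|(N)}{|Sh(x)|}\le\tfrac14\|g\|.$$

The set
$$G=\{(x,y)\in K\times P: |Eg(x)-g(y)|\le\tfrac14\|g\|\text{ for all }g\in C(L)\}$$
is closed. By Urysohn's lemma, for each $x$ there is at most one $y$ with $(x,y)\in G$. So $G$ is the graph of a continuous map $\psi$ on a closed set $F\subseteq K$. We have shown that $\psi(F)\supseteq\pi(O)$, and $\pi(O)$ has nonempty interior in $P$. ∎

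## 3. Proof of Theorem A

We use the standard device of distinguishing structures by ladder systems on disjoint stationary sets. A different stationary set is placed at each node of a tree.

### The space

Put $\kappa=\tau^+$. Assume $X\subseteq[0,1]^I$ with $|I|=\tau$, and fix a dense set $D\subseteq X$ with $|D|\le\tau$. For each $\delta<\kappa$ of cofinality $\omega$, fix a cofinal set $C_\delta\subseteq\delta$ of order type $\omega$. Choose pairwise disjoint stationary sets
$$\Omega_t\subseteq\{\delta<\kappa:\operatorname{cf}\delta=\omega\},\qquad t\in(D\times\kappa\times\kappa)^{<\omega}.$$
Let $\mathcal T$ be the tree of finite sequences with root $\emptyset$ in which the immediate successors of $t$ are
$$t^\frown(d,\alpha,\delta),\qquad d\in D,\quad\delta\in\Omega_t,\quad\alpha\in C_\delta .$$

To each $t\in\mathcal T$ we assign its own *block* of coordinates. It consists of the symbols $(t,i)$ for $i\in I$, together with the *marks*
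$$a(t,d,\alpha)\quad(d\in D,\ \alpha<\kappa),\qquad b(t,d,\delta)\quad(d\in D,\ \delta\in\Omega_t).$$
Let $\Gamma$ be the union of the blocks. For an infinite branch $s=(d_n,\alpha_n,\delta_n)_{n<\omega}$ of $\mathcal T$, define $v_s\in[0,1]^\Gamma$ by
$$v_s(s|n,i)=d_n(i),\qquad v_s(a(s|n,d_n,\alpha_n))=v_s(b(s|n,d_n,\delta_n))=1,$$
with all other coordinates zero. Let $K$ be the closure of the set of all $v_s$.

On $K$, marks take only the values $0$ and $1$. Put $K_\emptyset=K$ and
$$K_{t^\frown(d,\alpha,\delta)}=\{p\in K:p(a(t,d,\alpha))=p(b(t,d,\delta))=1\}.$$
Each $K_t$ is clopen and is the closure of $\{v_s:s\supseteq t\}$. The following properties hold for the points $v_s$ and pass to every $p\in K$.

1. The nodes $t$ with $p\in K_t$ form a chain closed under initial segments, and $p$ vanishes on the blocks of all other nodes.
2. If $p\in K_t$, then $p(t,\cdot)\in X$. On the blocks of proper initial segments of $t$, the point $p$ agrees with every $v_s$ such that $s\supseteq t$.
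3. In the block of $t$, the point $p$ is nonzero on at most one $a$-mark and at most one $b$-mark. If both occur, they are $a(t,d,\alpha)$ and $b(t,d,\delta)$ for some $d\in D$, $\delta\in\Omega_t$ and $\alpha\in C_\delta$.

It follows that $\bigcap_nK_{s|n}=\{v_s\}$. Hence **every nonempty open subset of $K$ contains some $K_t$.**

Next, **every $K_t$ contains a copy of $X$.** Let $X_t$ be the compact set of those $p\in K_t$ which vanish on all marks in the block of $t$. The map $p\mapsto p(t,\cdot)$ embeds $X_t$ into $X$. Given $d\in D$, choose points $p_j\in K_{t^\frown(d,\alpha_j,\delta_j)}$, $j<\omega$, with the $\alpha_j$ distinct and the $\delta_j$ distinct. Any cluster point of $(p_j)$ lies in $X_t$ and is mapped to $d$. So the embedding is onto $X$.

By (1) and (2), the projection of $K$ onto the mark coordinates has fibres which embed into $X$. Its range is zero-dimensional. The theorem on dimension-lowering maps [En, Theorem 3.3.10] gives $\dim K\le\dim X$, and hence equality.

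We have $|\Gamma|=\kappa$, and $K$ has $\kappa$ disjoint nonempty open sets. So $w(K)=\kappa$.

If $X$ is metrizable, take $I=\omega$. Multiply each coordinate $(t,i)$ by $2^{-|t|-i}$, and each mark in the block of $t$ by $2^{-|t|}$. By (1) and (3), this maps $K$ homeomorphically onto a bounded, pointwise compact subset of $\ell_2(\Gamma)$. So $K$ is uniform Eberlein.

### Rigidity

**Lemma 3.1.** *Let $F\subseteq K$ be closed and let $\theta:F\to K$ be continuous. If $\theta(F)\supseteq K_t$, then $F\cap K_t\ne\emptyset$.*

*Proof.* The *height* of a node or coordinate is the largest of the ordinals $\alpha,\delta$ occurring in its name, or $0$ if there are none. For a coordinate this includes the ordinals in its node; the labels $d$ and $i$ are ignored. Let $r_\xi$ be the map which replaces all coordinates of height $\ge\xi$ by zero.

We first find a club $\mathcal C\subseteq\kappa$ such that
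$$r_\delta(F)\subseteq F\quad\text{and}\quad\theta r_\delta=r_\delta\theta\text{ on }F\qquad(\delta\in\mathcal C).\tag{3.1}$$
Let $G\subseteq K\times K$ be the graph of $\theta$, and let $r_\xi$ act on both factors. For $\xi<\kappa$, at most $\tau$ coordinates have height $<\xi$. So there is $G_\xi\subseteq G$ of size at most $\tau$ with $r_\xi(G_\xi)$ dense in $r_\xi(G)$.

Every point of $K$ has at most $\tau$ nonzero coordinates. Hence there is a club $\mathcal C$ of limit ordinals $\delta$ such that $r_\delta$ fixes every point of $\bigcup_{\xi<\delta}G_\xi$. For such $\delta$, each point of $r_\delta(G)$ can be approximated on any finite set of coordinates by points of this union. Thus $r_\delta(G)\subseteq G$, which is (3.1).

Suppose that $F\cap K_t=\emptyset$. Choose $\delta\in\Omega_t$ which is a limit point of $\mathcal C$ and exceeds the height of $t$. Fix $d\in D$. For $\alpha\in C_\delta$ choose $q_\alpha\in F$ with
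$$\theta(q_\alpha)\in K_{t^\frown(d,\alpha,\delta)},$$
and let $q\in F$ be a cluster point of the sequence $(q_\alpha)_{\alpha\in C_\delta}$. Then $\theta(q)$ equals $1$ at $b(t,d,\delta)$, so (3.1) implies $r_\delta q\ne q$.

Among the nonzero coordinates of $q$ of height $\ge\delta$, choose one, $c$, whose node $u$ is shortest. Then $q\in K_u$, so $u\ne t$. The node $u$ has height $<\delta$, since otherwise $q$ would have a nonzero mark of height $\ge\delta$ in an earlier block. Therefore $c$ is a mark $a(u,d',\beta)$ or $b(u,d',\beta)$ with $\beta\ge\delta$.

*Claim. There is $\xi<\delta$ such that no $p\in K$ with $p(c)=1$ has a nonzero coordinate with height in $[\xi,\delta)$.*

Let $p(c)=1$. The nonzero coordinates of $p$ in blocks before $u$, and the coordinates $(u,i)$, have height at most that of $u$. The nonzero coordinates in blocks after $u$ have height at least $\beta$. It remains to consider a possible second mark in the block of $u$.

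* If $c=a(u,d',\beta)$, the second mark has height $>\beta$.
* If $c=b(u,d',\beta)$, the second mark is $a(u,d',\alpha)$ with $\alpha\in C_\beta$. Here $\beta\in\Omega_u$ and $\delta\in\Omega_t$, so $\beta>\delta$. Hence $C_\beta\cap\delta$ is finite.

This proves the claim.

We may take $\xi\in\mathcal C$. Since $q(c)=1$, there is $\alpha\in C_\delta$ with $\alpha\ge\xi$ and $q_\alpha(c)=1$. The claim gives $r_\xi q_\alpha=r_\delta q_\alpha$, so $r_\xi\theta(q_\alpha)=r_\delta\theta(q_\alpha)$ by (3.1). But $\theta(q_\alpha)$ equals $1$ at $a(t,d,\alpha)$, whose height lies in $[\xi,\delta)$. This is a contradiction. ∎

**Lemma 3.2.** *Under the assumptions of Lemma 3.1, $K_t\subseteq F$ and $\theta$ is the identity on $K_t$.*

*Proof.* For $u\supseteq t$, apply Lemma 3.1 to the restriction of $\theta$ to $\theta^{-1}(K_u)$. This gives $K_u\cap\theta^{-1}(K_u)\ne\emptyset$. Intersecting these compact sets along a branch $s\supseteq t$, we get $v_s\in F$ and $\theta(v_s)=v_s$. These points are dense in $K_t$. ∎

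*Proof of Theorem A.* Suppose $C(K)\hookrightarrow C(L)\hookrightarrow C(K)$. By Lemma 2.1 applied to the first embedding, a closed subset of $L$ maps onto some $K_t$. Restricting, we obtain a closed set $P\subseteq L$ and an irreducible map $\varphi:P\to K_t$.

Apply Lemma 2.1 to the second embedding and to $P$. We obtain a closed set $F\subseteq K$ and a continuous $\psi:F\to P$ whose image has nonempty interior in $P$. By irreducibility, $\varphi\psi(F)$ contains some $K_u$. By Lemma 3.2, $K_u\subseteq F$ and $\varphi\psi$ is the identity on $K_u$. Thus $\psi$ embeds $K_u$, and with it $X$, into $L$. ∎

## 4. Trees of functions on a Hilbert ball

From now on $B$ is the unit ball of $\ell_2(\Gamma)$ for an arbitrary set $\Gamma$. Its weak topology is the topology of coordinatewise convergence. By the Stone–Weierstrass theorem, for each $f\in C(B)$ we can fix a countable set $J(f)\subseteq\Gamma$ such that $f(q)$ depends only on $q|J(f)$.

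The proof of the next lemma glues vectors along a $\Delta$-system. Arguments of this kind appear in the study of $B$ in [Av1], [Av2] and [AM].

**Lemma 4.1.** *Let $f_t\in C(B)$ for $t\in\omega_1^{<\omega}$. Suppose that, for some constant $M$,*
$$\sum_{\alpha<\omega_1}|f_{t^\frown\alpha}(q)|\le M\qquad\text{for all }t\text{ and all }q\in B.$$
*Then there is $\sigma\in\omega_1^{\omega}$ such that $\liminf_k|f_{\sigma|k}(q)|=0$ whenever $\|q\|<1$.*

*Proof.* Fix a node $s$ and $0<\varepsilon<1$. For $t\supseteq s$ let
$$O_t=\{q\in B:|f_{t|k}(q)|>\varepsilon\text{ whenever }|s|\le k\le|t|\}.$$
It suffices to find $t\supseteq s$ such that $O_t$ contains no $q$ with $\|q\|^2\le1-\varepsilon$. Indeed, we then obtain $\sigma$ by doing this successively for $\varepsilon=\frac12,\frac13,\dots$, each time starting from a proper extension of the previous node.

Suppose there is no such $t$. Then $d(t)=\inf\{\|q\|^2:q\in O_t\}\le1-\varepsilon$ for all $t\supseteq s$. Fix an integer $R>M/\varepsilon$ and put $\eta=\varepsilon/R$. Choose $t\supseteq s$ with $d(t)+\eta>\sup_{u\supseteq s}d(u)$.

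For each $\alpha<\omega_1$ choose a finitely supported vector $q_\alpha\in O_{t^\frown\alpha}$ with rational coordinates and $\|q_\alpha\|^2<d(t)+\eta$. Since $O_{t^\frown\alpha}$ is open, there is a finite set $J_\alpha\supseteq\operatorname{supp}q_\alpha$ such that every $q\in B$ agreeing with $q_\alpha$ on $J_\alpha$ lies in $O_{t^\frown\alpha}$. Passing to an uncountable set of indices, we may assume that:

* the sets $J_\alpha$ form a $\Delta$-system with root $J$;
* $q_\alpha=w+z_\alpha$, where $w$ is a fixed vector supported in $J$ and $z_\alpha$ is supported in $J_\alpha\setminus J$;
* each $J_\alpha\setminus J$ misses the countable set $\bigcup_{k\le|t|}J(f_{t|k})$.

Since $q_\alpha\in O_t$, the last condition gives $w\in O_t$. Hence $\|w\|^2\ge d(t)$, and so $\|z_\alpha\|^2<\eta$.

Take distinct indices $\alpha_1,\dots,\alpha_R$ and put $q=w+z_{\alpha_1}+\dots+z_{\alpha_R}$. Then
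$$\|q\|^2=\|q_{\alpha_1}\|^2+\sum_{r=2}^R\|z_{\alpha_r}\|^2<d(t)+R\eta\le1 .$$
Also $q$ agrees with $q_{\alpha_r}$ on $J_{\alpha_r}$ for each $r$. Therefore $\sum_r|f_{t^\frown\alpha_r}(q)|>R\varepsilon>M$, a contradiction. ∎

*Proof of Theorem C.* Suppose $C(K_1\times K_2)\hookrightarrow C(B)$. Apply Lemma 2.1 with $P=K_1\times K_2$ to obtain $F\subseteq B$, $\psi$ and $E$. The set $\psi(F)$ contains a nonempty open rectangle $O_1\times O_2$.

Put $U_\emptyset=O_2$ and $h_\emptyset=1$. Given a nonempty open set $U_t\subseteq K_2$, use the failure of ccc to choose continuous functions $h_{t^\frown\alpha}:K_2\to[0,1]$, $\alpha<\omega_1$, with pairwise disjoint closed supports contained in $U_t$. Choose them so that $h_{t^\frown\alpha}=1$ on a nonempty open set $U_{t^\frown\alpha}$.

Regard $h_t$ as a function on $K_1\times K_2$. Lemma 4.1 applies to $f_t=Eh_t$, with $M=\|E\|$, and gives a branch $\sigma$. By compactness there is $x\in\bigcap_kU_{\sigma|k}$.

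On the compact set $F_x=\psi^{-1}(K_1\times\{x\})$ we have $f_{\sigma|k}\ge\frac34$ for all $k$. So $F_x$ lies in the unit sphere, where the weak and norm topologies coincide. Hence $F_x$ and $\psi(F_x)$ are metrizable compacta. But $\psi(F_x)$ contains $O_1\times\{x\}$, which is not ccc. This proves the first assertion.

For uncountable $\kappa$, the space $A(\kappa)^\omega$ is homeomorphic to its square and has no nonempty ccc open set. It remains to check that $B$ has no nonempty ccc open set when $\Gamma$ is uncountable. A nonempty open set $O\subseteq B$ contains $\{q\in B:q|J=w|J\}$ for some finite $J$ and some $w$ supported in $J$ with $\rho=1-\|w\|^2>0$. The open sets
$$\{q\in O:\|q|J\|^2>\|w\|^2-\rho/4,\ \ q(\gamma)^2>3\rho/4\},\qquad\gamma\notin J,$$
are nonempty and pairwise disjoint. ∎

## 5. Proof of Theorem B

In this section $\kappa=\mathfrak c^+$ and $\lambda=\mathfrak c^{+\omega}$. The main step is the following.

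**Proposition 5.1.** *Let $L$ be a compact space with clopen subsets $W_{k,\beta}$ $(k<\omega,\ \beta<\lambda)$ such that:*

*(a) for each $k$, every point of $L$ lies in $W_{k,\beta}$ for only finitely many $\beta$;*

*(b) $\bigcap_kW_{k,\beta_k}\ne\emptyset$ for every sequence $(\beta_k)\in\lambda^\omega$.*

*Then $C(L)$ does not embed isomorphically into $C(B)$, for any $\Gamma$.*

*Proof of Theorem B from Proposition 5.1.* Let $|\Gamma|\ge\lambda$, let $L$ be zero-dimensional, and suppose $C(B)\hookrightarrow C(L)$. It suffices to find sets satisfying (a) and (b).

Lemma 2.1 gives a closed set $F\subseteq L$, a map $\psi:F\to B$ and an operator $E:C(B)\to C(L)$. Since $\psi(F)$ has nonempty interior, it contains $\{q\in B:q|J=w|J\}$ for some finite $J$ and some $w$ supported in $J$ with $\|w\|<1$. Choose $r_k>0$ with $\sum_kr_k^2\le1-\|w\|^2$. Choose distinct $\gamma(k,\beta)\in\Gamma\setminus J$ for $k<\omega$ and $\beta<\lambda$, and put
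$$g_{k,\beta}(q)=\min\{1,\ q(\gamma(k,\beta))^2/r_k^2\}.$$
Then $\sum_\beta g_{k,\beta}\le r_k^{-2}$, so $\sum_\beta|Eg_{k,\beta}|\le\|E\|r_k^{-2}$ pointwise. As $L$ is zero-dimensional, there are clopen sets with
$$\{Eg_{k,\beta}\ge\tfrac34\}\subseteq W_{k,\beta}\subseteq\{Eg_{k,\beta}>\tfrac12\}.$$
They satisfy (a). Given $(\beta_k)$, choose $y\in F$ with $\psi(y)=w+\sum_kr_ke_{\gamma(k,\beta_k)}$. Then $Eg_{k,\beta_k}(y)\ge\frac34$ for all $k$, which proves (b). ∎

To prove the proposition we need trees of disjoint sets. Let $(G_\xi)_{\xi<\kappa}$ be clopen subsets of a compact space $L$ such that each point lies in $G_\xi$ for only countably many $\xi$. Write $G(a)=\bigcap_{\xi\in a}G_\xi$. For closed $U\subseteq L$ put
$$\Delta(U)=\{\delta<\kappa\text{ limit}: U\cap G(a)\ne\emptyset\text{ for some cofinal }a\subseteq\delta\}.$$
Call $U$ *large* if $\Delta(U)$ is stationary. Large sets are nonempty.

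**Lemma 5.2.** *If $U$ is large, there are finite sets $e_\alpha\subseteq\kappa$, $\alpha<\omega_1$, such that the sets $U\cap G(e_\alpha)$ are large and pairwise disjoint.*

*Proof.* For $\delta\in\Delta(U)$, use compactness and Zorn's lemma to choose a cofinal set $a_\delta\subseteq\delta$ which is maximal among the sets $a\subseteq\delta$ with $U\cap G(a)\ne\emptyset$. Each $a_\delta$ is countable.

For all but nonstationarily many $\delta\in\Delta(U)$, the set $U\cap G(e)$ is large for every finite $e\subseteq a_\delta$. Otherwise, by the pressing-down lemma, a single finite $e$ would be a counterexample for stationarily many $\delta$. All those $\delta$ belong to $\Delta(U\cap G(e))$, so $U\cap G(e)$ would be large after all.

Discard the exceptional $\delta$. Apply the $\Delta$-system lemma for $\mathfrak c^+$ countable sets, and discard the member equal to the root if there is one. We are left with $\kappa$ ordinals $\delta$ whose sets $a_\delta$ are pairwise incomparable. For two of them, $\delta<\delta'$, the maximality of $a_{\delta'}$ gives
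$$U\cap G(a_\delta)\cap G(a_{\delta'})=\emptyset .$$

Write $a_\delta$ as an increasing union of finite sets $a_\delta^m$, $m<\omega$. By compactness, for each pair there is $m$ with $U\cap G(a^m_\delta)\cap G(a^m_{\delta'})=\emptyset$. By the Erdős–Rado theorem $\mathfrak c^+\to(\omega_1)^2_\omega$, one $m$ works for all pairs from some uncountable set. The corresponding sets $a_\delta^m$ are as required. ∎

*Proof of Proposition 5.1.* Suppose that $S:C(L)\to C(B)$ satisfies $\|g\|\le\|Sg\|\le M\|g\|$. Put $\nu_q=S^*\delta_q$, so that $\|\nu_q\|\le M$ for $q\in B$. Fix integers
$$N\ge2M,\qquad n\ge16MN^2,$$
and identify $n$ with $\{0,\dots,n-1\}$.

We will find a closed set to which some $\nu_p$ gives mass at least $1$, but to which $\nu_q$ gives mass $0$ whenever $\|q\|<1$. Shrinking $N$ suitable coordinates of $p$ will then produce $N$ disjoint sets of mass greater than $\frac12$.

**Step 1. Choosing $n$ independent clopen sets.** Let $\mathcal A$ be the algebra of clopen sets generated by the $W_{k,\beta}$ with $k\ge n$ and $\beta<\kappa$. Then $|\mathcal A|\le\kappa$. For a tuple $(\beta_i)_{i<n}$ write
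$$V_i=W_{i,\beta_i},\qquad V(I)=\bigcap_{i\in I}V_i\quad(I\subseteq n),$$
$$\Gamma_i=\bigcup\{J(S1_{V(I)\cap Z}): I\subseteq n\setminus\{i\},\ Z\in\mathcal A\}.$$
The set $\Gamma_i$ has size at most $\kappa$ and depends only on $(\beta_j)_{j\ne i}$. We claim that the tuple can be chosen so that
$$|\nu_q|(V_i)=0\quad\text{whenever } i<n,\ q\in B\text{ and }\operatorname{supp}q\subseteq\Gamma_i.\tag{5.1}$$

At most $\kappa^{\aleph_0}=\kappa$ vectors $q$ are supported in $\Gamma_i$. For each of them, (a) implies that $|\nu_q|(W_{i,\beta})>0$ for only countably many $\beta$. So each choice of $(\beta_j)_{j\ne i}$ forbids at most $\kappa$ values of $\beta_i$.

Choose $\beta_{n-1},\dots,\beta_0$ in this order, with $\beta_i<\kappa^{+(i+1)}$. When $\beta_i$ is to be chosen, there are at most $\kappa^{+i}$ possibilities for $(\beta_j)_{j<i}$. We can therefore avoid all the values forbidden by any of them. This gives (5.1). Put $V=\bigcap_{i<n}V_i$.

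**Step 2. A set detected only from the sphere.** Put $G_{\omega\cdot\beta+k}=W_{n+k,\beta}$ for $\beta<\kappa$ and $k<\omega$. By (a), each point lies in $G_\xi$ for only countably many $\xi$. By (b), the set $\Delta(V)$ contains every $\delta<\kappa$ of cofinality $\omega$ with $\omega\cdot\delta=\delta$. Thus $V$ is large.

Repeated use of Lemma 5.2 gives sets $Z_t\in\mathcal A$, $t\in\omega_1^{<\omega}$, decreasing along branches, with the following properties. Each $V\cap Z_t$ is large, and for each $t$ the sets $V\cap Z_{t^\frown\alpha}$, $\alpha<\omega_1$, are pairwise disjoint.

Apply Lemma 4.1 to $f_t=S1_{V\cap Z_t}$. For the resulting branch $\sigma$, write $Z_k=Z_{\sigma|k}$ and $Z=\bigcap_kZ_k$. Then $V\cap Z\ne\emptyset$. Since $S1_{V\cap Z_k}(q)\to\nu_q(V\cap Z)$ for every $q$, we have
$$\nu_q(V\cap Z)=0\qquad\text{whenever }\|q\|<1.\tag{5.2}$$

Take $y\in V\cap Z$ and a measure $m$ on $B$ with $\|m\|\le1$ and $S^*m=\delta_y$. By dominated convergence, $\int\nu_q(V\cap Z)\,dm(q)=1$. So there is $p\in B$ with $|\nu_p(V\cap Z)|\ge1$. Replacing $S$ by $-S$ if necessary, assume that
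$$\nu_p(V\cap Z)\ge1.\tag{5.3}$$

By (5.1) and (5.3), for each $i<n$ there is $\gamma_i\in\operatorname{supp}p\setminus\Gamma_i$. For integers $s\ge1$, let $p^{i,s}$ be obtained from $p$ by multiplying the coordinate $\gamma_i$ by $1-1/s$. Then $\|p^{i,s}\|<1$, and $p^{i,s}\to p$ as $s\to\infty$.

**Step 3. Separating the perturbations.** For an $N$-element set $D\subseteq n$ and $i\in D$, let
$$A_{D,i}=V\bigl((n\setminus D)\cup\{i\}\bigr)\supseteq V.$$
Define
$$e_s(D)=\sum_{i\in D}\bigl(|\nu_p|+|\nu_{p^{i,s}}|\bigr)(A_{D,i}\setminus V).$$

Choose $D$ uniformly at random. Fix $i<n$ and $y\in L\setminus V$, and pick $j$ with $y\notin V_j$. The event "$i\in D$ and $y\in A_{D,i}$" requires $j\ne i$ and $\{i,j\}\subseteq D$. Its probability is therefore at most $N^2/n^2$. Integrating over $y$ and summing over $i$, we get
$$\mathbb E\,e_s(D)\le n\cdot2M\cdot N^2/n^2\le\tfrac18 .$$
There are only finitely many sets $D$, so one of them satisfies $e_s(D)\le\frac18$ for all $s$ in an infinite set $\Sigma$. Fix this $D$.

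For $i\in D$ put $A_i=A_{D,i}$ and $f_{i,k}=S1_{A_i\cap Z_k}$. By (5.2) and (5.3),
$$\lim_kf_{i,k}(p)\ge\tfrac78,\qquad\lim_kf_{i,k}(p^{i,s})\le\tfrac18\quad(s\in\Sigma).\tag{5.4}$$
If $j\in D\setminus\{i\}$, then $V_j$ does not occur in the definition of $A_i$, so $f_{i,k}$ depends only on the coordinates in $\Gamma_j$. Consequently,
$$f_{i,k}\text{ does not depend on the coordinate }\gamma_j\qquad(j\in D\setminus\{i\}).\tag{5.5}$$
By (5.4), $f_{i,k}$ does depend on $\gamma_i$ for large $k$. Hence the coordinates $\gamma_i$, $i\in D$, are distinct.

**Step 4. The contradiction.** Relabel $D$ as $\{1,\dots,N\}$. Choose $k_1$ such that $f_{i,k}(p)>\frac34$ for all $i\in D$ and all $k\ge k_1$. Given $k_i$, use the continuity of $f_{i,k_i}$ to choose $s_i\in\Sigma$, and then (5.4) to choose $k_{i+1}>k_i$, so that
$$f_{i,k_i}(p^{i,s_i})>\tfrac34,\qquad f_{i,k_{i+1}}(p^{i,s_i})<\tfrac14 .$$

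Let $q\in B$ be obtained from $p$ by multiplying each coordinate $\gamma_i$, $1\le i\le N$, by $1-1/s_i$. By (5.5), $f_{i,k}(q)=f_{i,k}(p^{i,s_i})$ for all $i$ and $k$. Therefore
$$\nu_q\bigl(A_i\cap(Z_{k_i}\setminus Z_{k_{i+1}})\bigr)=f_{i,k_i}(q)-f_{i,k_{i+1}}(q)>\tfrac12\qquad(1\le i\le N).$$
These $N$ sets are pairwise disjoint. Thus $\|\nu_q\|>N/2\ge M$, a contradiction. ∎

## 6. Proof of Theorem D

By the Amir–Lindenstrauss theorem, we may assume that $K$ is a pointwise compact subset of some $c_0(\Gamma)$. Since $K$ is nonmetrizable, there are distinct $\gamma_\alpha\in\Gamma$ and points $x_\alpha\in K$, $\alpha<\omega_1$, with $x_\alpha(\gamma_\alpha)\ne0$. We use $\mathfrak b$ as in [Ma], but on all coordinates at once.

Since $x_\alpha\in c_0(\Gamma)$, the set
$$R_\alpha=\{0\}\cup\{x_\alpha(\gamma):\gamma\in\Gamma\}$$
is countable and compact. As $\omega_1<\mathfrak b\le\mathfrak c$, there is a dense sequence $(u_n)$ in $\mathbb R$ which avoids $\bigcup_\alpha R_\alpha$. Define
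$$g_\alpha(n)=\lceil1/\operatorname{dist}(u_n,R_\alpha)\rceil .$$
Because $\mathfrak b>\omega_1$, a single function eventually dominates every $g_\alpha$. One of its countably many finite modifications, say $g$, dominates $g_\alpha$ everywhere for all $\alpha$ in an uncountable set $A$.

The set
$$R=\{r\in\mathbb R:|r-u_n|\ge1/g(n)\text{ for all }n\}$$
is closed and contains no nondegenerate interval, so it is zero-dimensional. Hence $K\cap R^\Gamma$ is a zero-dimensional closed subspace of $K$. It contains $x_\alpha$ for every $\alpha\in A$. A separable subset of $c_0(\Gamma)$ is supported on countably many coordinates, so this compact subspace is not metrizable. ∎

In particular, if $\mathfrak b>\omega_1$, then every Eberlein compactum of weight $\omega_1$ has a zero-dimensional closed subspace of weight $\omega_1$. Together with the Luzin set example of [Ma], this shows that the statement is independent of ZFC.

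## References

[AA] S. A. Argyros and A. D. Arvanitakis, *A characterization of regular averaging operators and its consequences*, Studia Math. 151 (2002).

[Av1] A. Avilés, *The unit ball of the Hilbert space in its weak topology*, Proc. Amer. Math. Soc. 135 (2007).

[Av2] A. Avilés, *Compact spaces that do not map onto finite products*, arXiv:1001.4719.

[AKa] A. Avilés and O. F. K. Kalenda, *Compactness in Banach space theory – selected problems*, arXiv:1005.4303.

[AKo] A. Avilés and P. Koszmider, *A continuous image of a Radon–Nikodým compact space which is not Radon–Nikodým*, Duke Math. J. 162 (2013); arXiv:1112.4152.

[AM] A. Avilés and W. Marciszewski, *Extension operators on balls and on spaces of finite sets*, Studia Math. 227 (2015).

[En] R. Engelking, *Theory of Dimensions, Finite and Infinite*, Heldermann, 1995.

[Gl] D. Głodkowski, *A Banach space C(K) reading the dimension of K*, arXiv:2207.00149.

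[Je] T. Jech, *Set Theory*, third edition, Springer, 2003.

[Ko1] P. Koszmider, *Banach spaces of continuous functions with few operators*, Math. Ann. 330 (2004).

[Ko2] P. Koszmider, *A survey on Banach spaces C(K) with few operators*, RACSAM 104 (2010).

[Ko3] P. Koszmider, *On the problem of compact totally disconnected reflection of nonmetrizability*, Topology Appl. 213 (2016); arXiv:1509.05282.

[Ma] W. Marciszewski, *On two problems concerning Eberlein compacta*, RACSAM 115 (2021).

[Mi] A. A. Miljutin, *Isomorphism of the spaces of continuous functions over compact sets of the cardinality of the continuum*, Teor. Funkcii Funkcional. Anal. i Priložen. 2 (1966).

[Pe] A. Pełczyński, *Linear extensions, linear averagings, and their applications to linear topological classification of spaces of continuous functions*, Dissertationes Math. 58 (1968).

[Pl1] G. Plebanek, *A construction of a Banach space C(K) with few operators*, Topology Appl. 143 (2004).

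[Pl2] G. Plebanek, *On isomorphisms of Banach spaces of continuous functions*, Israel J. Math. 209 (2015); arXiv:1302.3211.

[Pl3] G. Plebanek, *Musing on Kunen's compact L-space*, arXiv:2012.01849.
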